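# The optimal Marcinkiewicz theorem for Schur multipliers, and the failure of Rubio de Francia's inequality in Schatten classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chuah, Liu and Mei proved that a Schur multiplier whose rows and columns have bounded variation on dyadic blocks is bounded on the Schatten class $S_p$, with norm $O(p^3)$ as $p\to\infty$. We show that the sharp order is $p^{3/2}$, and that bounded variation can be replaced by bounded $q$-variation if and only if $|1/p-1/2|<1/(2q)$. This settles both problems posed in their paper. The same construction shows that $S_p$, $2<p<\infty$, fails the Littlewood–Paley–Rubio de Francia property.

## 1. Introduction

For $m:\mathbb Z^2\to\mathbb C$, let $M_mA=(m(x,y)A_{xy})$. The symbol $m$ is *Toeplitz* if it depends only on $y-x$. We write $\|M_m\|_p$ for the norm on $S_p$ and $\|M_m\|_{p,cb}$ for the norm of $M_m\otimes\mathrm{id}_{S_p}$. Put $p^*=\max(p,p')$.

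For an interval $I\subset\mathbb Z$, set
$$\|\phi\|_{V_q(I)}=\sup_I|\phi|+\sup_{t_0<\dots<t_k\text{ in }I}\Big(\sum_i|\phi(t_i)-\phi(t_{i-1})|^q\Big)^{1/q}.$$
With $x\in\mathbb Z$, and $I$ ranging over $\{0\}$ and the blocks $\pm[2^{j-1},2^j)$, $j\ge1$, define
$$[m]_q=\sup_{x,I}\big(\|m(x,x+\cdot)\|_{V_q(I)}+\|m(x+\cdot,x)\|_{V_q(I)}\big).$$

### Previous results

The main theorem of Chuah, Liu and Mei [CLM] is
$$\|M_m\|_{p,cb}\le C(p^*)^3[m]_1,\qquad 1<p<\infty.$$
Boundedness in the Toeplitz case is due to Bourgain [B]. González-Pérez, Parcet, Pérez García and Ricard [GPPR] gave a second proof in the general case. Under the stronger Hörmander–Mikhlin condition the order is $p^*$ [CGPT].

The paper [CLM] ends with two problems.

1. What is the optimal order in $p$? For scalar Fourier multipliers it is $(p^*)^{3/2}$, by Tao and Wright [TW].
2. Does $\sup_x\|m(x,\cdot)\|_{V_2(\mathbb Z)}<\infty$ imply boundedness on $S_p$ for all $1<p<\infty$? The authors learned this question from Potapov and Sukochev, and it stems from work of Birman and Solomyak.

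For scalar Fourier multipliers, bounded $q$-variation on dyadic blocks suffices when $|1/p-1/2|<1/q$, by Coifman, Rubio de Francia and Semmes [CRS]. Their proof rests on Rubio de Francia's inequality [R].

A Banach space $E$ has property $\mathrm{LPR}_r$, $2\le r<\infty$, if
$$\Big(\mathbb E\Big\|\sum_I\varepsilon_IP_If\Big\|_{L_r(\mathbb T;E)}^r\Big)^{1/r}\le C\|f\|_{L_r(\mathbb T;E)}$$
for all finite families of disjoint intervals $I\subset\mathbb Z$. Here $P_I$ is the Fourier projection and the $\varepsilon_I$ are independent random signs. For $E=S_p$, $2<p<\infty$, the inequality holds for intervals of equal length [HTY]. The general case is a long-standing open problem; see [Pa, DLV, CH]. Chen and Hong [CH] recently disproved an analogue for Vilenkin systems and left the trigonometric problem open.

### New results

**Theorem A (exact range).** Let $1\le q<\infty$ and $1<p<\infty$. The following are equivalent.

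- (a) $|1/p-1/2|<1/(2q)$.
- (b) $\|M_m\|_{p,cb}\le C_{p,q}[m]_q$ for all $m$.
- (c) $M_m$ is bounded on $S_p$ for every Toeplitz $m$ with $[m]_q<\infty$.
- (d) $M_m$ is bounded on $S_p$ whenever $\sup_x\|m(x,\cdot)\|_{V_q(\mathbb Z)}<\infty$.

Thus Problem 2 has a negative answer: bounded $2$-variation suffices exactly for $4/3<p<4$. By (c), the completely bounded form of the theorem of [CRS] is false.

**Theorem B (sharp constant).** There are absolute constants $c,C>0$ such that, for $1<p<\infty$,
$$c\,(p^*)^{3/2}\le\sup_{[m]_1\le1}\|M_m\|_p\le\sup_{[m]_1\le1}\|M_m\|_{p,cb}\le C\,(p^*)^{3/2}.$$

**Theorem C.** For $2<p<\infty$, the space $S_p$ fails $\mathrm{LPR}_r$ for every $2\le r<\infty$.

The sufficiency of (a) is a routine interpolation (§6). The substance of Theorem A is its necessity. In §2 we show that interval multipliers on a left-ordered group $F_2\times\mathbb Z$ control Fourier multipliers on $L_p(\mathbb T,|\theta|^{p-2}d\theta)$. In §3 we transfer them to finite matrices by Ramsey's theorem, and §4 gives the counterexamples. Theorem B is proved independently in §5.

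## 2. An ordered group

### The order

Let $F$ be the free group of rank two. Label its four letters by the nonzero elements of $\mathbb Z/5$, so that the inverse of the letter $s$ is $-s$. For a reduced word $v=s_1\cdots s_k$, put $s_0=s_{k+1}=0$. The *code* of $v$ is
$$(s_0+s_1,\ s_1+s_2,\ \dots,\ s_k+s_{k+1}),$$
with digits represented in $\{0,\dots,4\}$.

The identity $e$ has code $(0)$, and no other code contains the digit $0$. A code determines $s_1,s_2,\dots$ successively and ends when $0$ is recovered, so no code is a prefix of another. Order $F$ lexicographically by codes. Its least element is $e$.

Let $G=F\times\langle z\rangle\cong F\times\mathbb Z$. The next lemma is an instance of the standard lifting of a circular order (see [G]).

**Lemma 1.** There are a left-invariant total order on $G$ with $z>e$ and a function $\rho:F\to\mathbb Z$ such that $[e,z)=\{vz^{\rho(v)}:v\in F\}$ and
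$$\rho(v^{-1}w)=\rho(w)-\rho(v)+\mathbf 1_{w<v}\qquad(v,w\in F).\tag{1}$$
In (1), $w<v$ refers to the lexicographic order of $F$.

*Proof.* Left multiplication by a letter $s$ changes only the beginning of a code, by the rules
$$(i-s)\mapsto(s,i),\qquad(-s,i)\mapsto(s+i),\qquad i=1,2,3,4.$$
The eight prefixes $(1-s),\dots,(4-s),(-s,1),\dots,(-s,4)$ partition $F$ into intervals, listed in increasing order up to a cyclic shift. The same holds for their images $(s,1),\dots,(s,4),(s+1),\dots,(s+4)$. Hence $F=F'\sqcup F''$, where $F'<F''$, multiplication by $s$ is increasing on each part, and $sF''<sF'$.

Order $\mathbb Z\times F$ lexicographically. For the two free generators $s$, the maps
$$(i,v)\mapsto(i+\mathbf 1_{F''}(v),sv)$$
are increasing bijections commuting with $z:(i,v)\mapsto(i+1,v)$. They define a simply transitive action of $G$. Pull back the order by $g\mapsto g(0,e)$.

The element $\sigma(v)$ sending $(0,e)$ to $(0,v)$ has the form $vz^{\rho(v)}$, and $[e,z)=\sigma(F)$. With $\epsilon=\mathbf 1_{w<v}$ we have $\sigma(v)\le z^\epsilon\sigma(w)<z\sigma(v)$. So $z^\epsilon\sigma(v)^{-1}\sigma(w)$ lies in $[e,z)$ and therefore equals $\sigma(v^{-1}w)$. This is (1). ∎

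### An element supported in $[e,z)$

For $\Gamma=F$ or $G$, an element $f\in\mathbb C[\Gamma]$ acts on $\ell_2(\Gamma)$ by the matrix $(f(g^{-1}h))_{g,h}$. We use the usual trace $\tau(f)=f(e)$ and norms $\|f\|_p=\tau(|f|^p)^{1/p}$.

For $f\in\mathbb C[G]$ and $\zeta\in\mathbb T$, let $f_\zeta\in\mathbb C[F]$ be obtained by substituting $\zeta$ for $z$. Then
$$\|f\|_p^p=\int_{\mathbb T}\|f_\zeta\|_p^p\,d\zeta.\tag{2}$$
For even $n\ge2$, define
$$b=\sum_{1\le|v|\le n}3^{-|v|/2}\,vz^{\rho(v)}.$$
Then $z^jb$ is supported in $[z^j,z^{j+1})$.

**Lemma 2.** For all $\zeta\in\mathbb T$,
$$\|b_\zeta\|_2^2=\tfrac43n,\qquad \|b_\zeta\|_\infty\le Cn^2\big(|1+\zeta|+n^{-1/2}\big),\qquad \|b_\zeta\|_3^3\ge\tfrac1{18}|1+\zeta|\,n^3.$$

*Proof.* There are $4\cdot3^{k-1}$ words of length $k$, which gives the first formula.

Let $K(v,w)=3^{-|v^{-1}w|/2}$ if $1\le|v^{-1}w|\le n$, and $K(v,w)=0$ otherwise. Let $K_+$ and $K_-$ be the parts of $K$ where $v<w$ and $v>w$. By (1), the matrix of $b_\zeta$ is conjugate, by the diagonal unitary with entries $\zeta^{\rho(v)}$, to
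$$K_++\zeta K_-=\frac{1+\zeta}2K+\frac{1-\zeta}2(K_+-K_-).\tag{3}$$

*The operator norm.* View $F$ as a tree rooted at $e$, and put
$$U\delta_v=3^{-1/2}\sum_{w\text{ child of }v}\delta_w.$$
The operator $U$ maps into $\delta_e^\perp$ and is isometric on that subspace, so its powers are uniformly bounded.

For distinct siblings $v,w$, let $J(v,w)=1$, and let $\Sigma(v,w)$ be $1$ if $v<w$ and $-1$ if $v>w$. All other entries of $J$ and $\Sigma$ are zero. Both have norm at most $3$.

As in Haagerup [H], we sort pairs of vertices by their last common ancestor. If neither vertex is an ancestor of the other, their order is that of the two siblings from which they descend. Therefore
$$K=K_0+\frac13\sum_{i+j\le n-2}U^iJU^{*j},\qquad K_+-K_-=H_0+\frac13\sum_{i+j\le n-2}U^i\Sigma U^{*j}.$$
Here $i,j\ge0$, $K_0=\sum_{i=1}^n(U^i+U^{*i})$, and $H_0$ has entrywise absolute value $K_0$. In particular $\|H_0\|\le\|K_0\|\le Cn$ and $\|K\|\le Cn^2$.

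Let $Q$ be the orthogonal projection onto the functions that vanish at $e$ and have sum zero on each family of siblings. Since $\Sigma$ is antisymmetric on each such family, $(1-Q)\Sigma(1-Q)=0$. Thus
$$\Sigma=Q\Sigma+(1-Q)\Sigma Q.$$
Because $U^*Q=0$, the operators $U^iQ$ are contractions with mutually orthogonal ranges. Hence
$$\Big\|\sum_{i+j\le n-2}U^iQ\Sigma U^{*j}\Big\|^2\le\sum_{i=0}^{n-2}\Big\|\Sigma\sum_{j=0}^{n-2-i}U^{*j}\Big\|^2\le Cn^3.$$
The term containing $(1-Q)\Sigma Q$ is bounded in the same way after taking adjoints. So $\|K_+-K_-\|\le Cn^{3/2}$, and (3) gives the second estimate.

*The third moment.* Since $e$ is the least element and $K$ has zero diagonal, the symmetry $v\leftrightarrow w$ gives
$$\tau(b_\zeta^3)=\sum_{v,w}K(e,v)K(v,w)K(w,e)\,\zeta^{1+\mathbf 1_{w<v}}=\zeta\,\frac{1+\zeta}2\,K^3(e,e).$$
Fix $1\le i,j,k\le n/2$. Choose a vertex at depth $i$, a descendant $v$ of it $j$ levels lower, and a descendant $w$ of it $k$ levels lower through a different child. There are
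$$4\cdot3^{i-1}\cdot3^j\cdot2\cdot3^{k-1}=\tfrac89\,3^{i+j+k}$$
choices, each contributing $3^{-(i+j+k)}$ to $K^3(e,e)$. Thus $K^3(e,e)\ge n^3/9$. Finally, $\|b_\zeta\|_3^3\ge|\tau(b_\zeta^3)|$ by Hölder's inequality. ∎

Fix $2<p<\infty$. For $\beta=(\beta_j)_{0\le j<N}$, set
$$\widehat\beta(\theta)=\sum_j\beta_je^{ij\theta},\qquad \mathcal N(\beta)=\Big(\int_{-\pi}^{\pi}|\widehat\beta(\theta)|^p|\theta|^{p-2}d\theta\Big)^{1/p}.$$

**Lemma 3.** As $n\to\infty$, the lower and upper limits of
$$n^{3/p-2}\Big\|\sum_j\beta_j(-z)^jb\Big\|_p$$
lie between $c_p\mathcal N(\beta)$ and $C_p\mathcal N(\beta)$, where $c_p,C_p>0$ depend only on $p$.

*Proof.* Put $t=|1+\zeta|$. Lemma 2 gives
$$\|b_\zeta\|_p^p\le\|b_\zeta\|_2^2\|b_\zeta\|_\infty^{p-2}\le C_pn^{2p-3}(t+n^{-1/2})^{p-2}.$$
For the lower bound, suppose $t\ge n^{-1/2}$. Define a probability measure $\mu$ by
$$\int\varphi\,d\mu=\tau\big(|b_\zeta|^2\varphi(|b_\zeta|)\big)/\|b_\zeta\|_2^2.$$
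By Lemma 2, it is supported in $[0,Ctn^2]$ and has mean at least $ctn^2$. So it gives mass at least $c/(2C)$ to $[ctn^2/2,\infty)$. Consequently
$$\|b_\zeta\|_p^p=\tfrac43n\int s^{p-2}d\mu(s)\ge c_pn^{2p-3}t^{p-2}.$$
Now use (2) with $\zeta=-e^{i\theta}$, for which $t$ is comparable to $|\theta|$, and let $n\to\infty$. ∎

## 3. From the group to finite matrices

The next lemma uses Ramsey's theorem much as in Pestov's proof that $\mathrm{Aut}(\mathbb Q,<)$ is extremely amenable [Pe]. Related random increasing sequences appear in [GST].

**Lemma 4.** Let $W_0\subset G$ be finite and $\epsilon>0$. There are a finite set $X$ with a right $G$-action and a function $\ell:X\to\mathbb N$ such that $g\mapsto\ell(xg)$ is strictly increasing on $W_0$ for all but $\epsilon|X|$ points $x$.

*Proof.* Choose $R\ge1$ with $W_0\subset\{vz^j:|v|\le R,\ |j|\le R\}$. Choose an integer $T>2R$ and $\delta>0$ with $2R/T+R5^R\delta<\epsilon$. Put
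$$W=\{vz^j:|v|\le R,\ 0\le j<T\},\qquad W_s=W\cap s^{-1}W.$$
For a finite ordered set $Y$, let $\mathcal I(Y)$ be the set of strictly increasing maps $Y\to\mathbb N$. It is naturally identified with the set of $|Y|$-element subsets of $\mathbb N$.

If $\lambda\in\mathcal I(W)$, both $\lambda$ and $\lambda(s\,\cdot)$ restrict to elements of $\mathcal I(W_s)$, by left invariance. With $s$ ranging over the two free generators, define
$$\Delta(\lambda)=\big(\delta_{\lambda|W_s}-\delta_{\lambda(s\,\cdot)|W_s}\big)_s\in\bigoplus_s\ell_1(\mathcal I(W_s)).$$

We claim that $0$ is in the closed convex hull of these vectors. Otherwise Hahn–Banach gives bounded real functions $\varphi_s$ on $\mathcal I(W_s)$ with
$$\sum_s\big[\varphi_s(\lambda|W_s)-\varphi_s(\lambda(s\,\cdot)|W_s)\big]\ge1\qquad\text{for all }\lambda.$$
By Ramsey's theorem, there is an infinite $M\subset\mathbb N$ such that each $\varphi_s$ varies by at most $1/4$ on the $|W_s|$-element subsets of $M$. Any $\lambda$ with values in $M$ gives a contradiction.

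Using rational coefficients, we obtain a finite list $(\lambda_\alpha)_{\alpha\in V}$ with $\|\sum_\alpha\Delta(\lambda_\alpha)\|_1<\delta|V|$. For each generator $s$, the lists $(\lambda_\alpha|W_s)_\alpha$ and $(\lambda_\alpha(s\,\cdot)|W_s)_\alpha$ therefore agree as multisets, apart from at most $\delta|V|$ entries. So there is a permutation $\alpha\mapsto\alpha s$ of $V$ such that, for all but $\delta|V|$ indices $\alpha$,
$$\lambda_{\alpha s}(g)=\lambda_\alpha(sg)\qquad(g\in W_s).\tag{4}$$
The inverse permutation has the same property for $s^{-1}$. Since $F$ is free, these permutations define a right action of $F$ on $V$.

Iterating (4) along reduced words shows that, for all but $R5^R\delta|V|$ indices $\alpha$,
$$\lambda_{\alpha v}(z^j)=\lambda_\alpha(vz^j)\qquad(|v|\le R,\ 0\le j<T).\tag{5}$$
Let $X=V\times\mathbb Z/T$, with the action $(\alpha,i)\,vz^j=(\alpha v,i+j)$. Set $\ell(\alpha,i)=\lambda_\alpha(z^i)$ for $0\le i<T$. If $\alpha$ satisfies (5) and $R\le i<T-R$, then
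$$\ell((\alpha,i)g)=\lambda_\alpha(z^ig)\qquad(g\in W_0).$$
This is strictly increasing in $g$. ∎

**Proposition 5.** Let $f=\sum_{0\le j<N}f_j\in\mathbb C[G]$, with $f_j$ supported in $[z^j,z^{j+1})$. There is a sequence of finite square matrices $A$, of sizes $d$, with the following properties.

To each row $x$ are attached successive adjacent intervals of columns $I_{x,0},\dots,I_{x,N-1}$, possibly empty. Put $A_j=(\mathbf 1_{I_{x,j}}(y)A_{xy})$. Along the sequence, for all scalars $\beta_j$,
$$d^{-1/p}\|A\|_p\to\|f\|_p,\qquad d^{-1/p}\Big\|\sum_j\beta_jA_j\Big\|_p\to\Big\|\sum_j\beta_jf_j\Big\|_p,$$
$$d^{-1/p}\Big\|\Big(\sum_jA_j^*A_j\Big)^{1/2}\Big\|_p\to\Big\|\Big(\sum_jf_j^*f_j\Big)^{1/2}\Big\|_p.$$

*Proof.* Apply Lemma 4 with $\epsilon\to0$ and sets $W_0$ increasing to $G$, all containing $\operatorname{supp}f$ and $e,z,\dots,z^N$. Call the non-exceptional points of $X$ *good*. Put $d=|X|$, and enumerate $X$ so that $\ell$ is nondecreasing.

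Let $\pi(g)=(\mathbf 1_{y=xg})_{x,y}$ be the permutation representation. A fixed $g\ne e$ eventually moves every good point. Thus $d^{-1}\operatorname{tr}\pi(h)\to\tau(h)$ for all $h\in\mathbb C[G]$. Also $\|\pi(h)\|\le\sum_g|h(g)|$. Polynomial approximation of $t^{p/2}$ now gives the three limits with $\pi(f)$ and $\pi(f_j)$ in place of $A$ and $A_j$.

Take $A=\pi(f)$. For good $x$, set
$$I_{x,j}=\{y:\ell(xz^j)\le\ell(y)<\ell(xz^{j+1})\}.$$
For other $x$, let all the intervals be empty. If $x$ is good and $g\in\operatorname{supp}f$, then $xg\in I_{x,j}$ exactly when $z^j\le g<z^{j+1}$. Hence $A_j$ is $\pi(f_j)$ with the exceptional rows set to zero. Therefore
$$d^{-1/p}\|A_j-\pi(f_j)\|_p\le\epsilon^{1/p}\sum_g|f_j(g)|\to0.\qquad∎$$

## 4. The counterexamples

Fix $2<p<\infty$. In both proofs we apply Proposition 5 to $f_j=(-z)^jb$, $0\le j<N$. We first pass to the limit in that proposition, and then let $n\to\infty$ using Lemma 3.

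Let $\mathbf 1$ be the constant sequence of length $N$, and put $D=\widehat{\mathbf 1}$. Since $|D(\theta)|\le\min(N,\pi/|\theta|)$,
$$\mathcal N(\mathbf 1)^p\le C_pN.\tag{6}$$

### Proof of Theorem C

Suppose $S_p$ has $\mathrm{LPR}_r$. For a matrix $A$ from Proposition 5, consider
$$\Phi(t)=\big(e^{i(dx+y)t}A_{xy}\big)_{1\le x,y\le d}.$$
The frequency intervals $dx+I_{x,j}$ are pairwise disjoint. Let $A_{x,j}$ be $A_j$ with all rows except row $x$ set to zero. Then $\Phi(t)$ and $P_{dx+I_{x,j}}\Phi(t)$ are obtained from $A$ and $A_{x,j}$ by multiplying by the same two diagonal unitaries. So $\mathrm{LPR}_r$ and Jensen's inequality give
$$\Big\|\sum_jA_j^*A_j\Big\|_{p/2}=\Big\|\mathbb E\Big|\sum_{x,j}\varepsilon_{x,j}A_{x,j}\Big|^2\Big\|_{p/2}\le\mathbb E\Big\|\sum_{x,j}\varepsilon_{x,j}A_{x,j}\Big\|_p^2\le C^2\|A\|_p^2.$$
Since $f_j^*f_j=b^*b$, the first limit gives $\sqrt N\,\|b\|_p\le C\|f\|_p$. Lemma 3 and (6) then give $\sqrt N\le C'N^{1/p}$ for every $N$, which is false. ∎

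### Necessity of (a) in Theorem A

Suppose (a) fails. By duality, $\|M_m\|_p=\|M_m\|_{p'}$, so we may assume $p>2$. Then $q\ge p/(p-2)$. The $V_q$ norms decrease as $q$ increases, so we may also assume $q=p/(p-2)>1$.

Let $N=2^L$ with $L\ge3$, and set
$$\theta_k=2\pi2^k/N,\qquad \beta_j=\sum_{k=1}^{L-2}2^{-k/q}e^{-ij\theta_k}\quad(0\le j<N).$$
Then $|\beta_j|\le C_q$ and
$$|\beta_j-\beta_{j'}|\le C\sum_{k\ge1}2^{-k/q}\min(1,2^k|j-j'|/N)\le C_q(|j-j'|/N)^{1/q}.$$
Hence $\|\beta\|_{V_q}\le C_q$.

We have $\widehat\beta(\theta)=\sum_k2^{-k/q}D(\theta-\theta_k)$, where $|D(\theta)|=|\sin(N\theta/2)/\sin(\theta/2)|$. If $|\theta-\theta_k|\le\eta/N$ with $\eta\le1$, then
$$|D(\theta-\theta_k)|\ge N/2,\qquad |D(\theta-\theta_l)|\le C\eta N2^{-k}\quad(l\ne k).$$
For a small $\eta=\eta(q)$, it follows that $|\widehat\beta(\theta)|\ge N2^{-k/q}/4$ on this interval. These intervals are disjoint and $p/q=p-2$, so
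$$\mathcal N(\beta)^p\ge c_p\sum_{k=1}^{L-2}\frac1N\,N^p2^{-k(p-2)}\Big(\frac{2^k}N\Big)^{p-2}=c_pN(L-2).\tag{7}$$

The finite symbols $m(x,y)=\sum_j\beta_j\mathbf 1_{I_{x,j}}(y)$ have rows of $V_q$ norm at most $C_q$, and $M_mA=\sum_j\beta_jA_j$. By Proposition 5, Lemma 3, (6) and (7), one of them satisfies
$$\|M_m\|_p\ge c_p(L-2)^{1/p}.$$
Call it $m_L$, and let $d_L$ be its size. The block-diagonal sum of the $m_L$, extended by zero, contradicts (d).

To contradict (c), assign distinct integers $k(L,x)$ to the rows $x$ of all the matrices $m_L$, with $2^{k(L,x)}>d_L$. Define
$$\phi(2^{k(L,x)}+y)=m_L(x,y)\qquad(1\le y\le d_L),$$
and put $\phi=0$ elsewhere. Each dyadic block contains at most one of these rows, so the Toeplitz symbol $m(x,y)=\phi(y-x)$ has $[m]_q<\infty$. Its restriction to the rows $-2^{k(L,x)}$ and the columns $1,\dots,d_L$ is $m_L$. Thus $M_m$ is unbounded on $S_p$. ∎

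## 5. Proof of Theorem B

We work with matrices indexed by a finite list of integers, allowing repetitions. All constants are independent of the list, so the estimates are complete bounds.

We use two classical facts.

- Triangular truncation has norm at most $Cp^*$ on $S_p$ (Macaev; see [GK, Chapter III]).
- For self-adjoint $R$, the function $P\mapsto\operatorname{tr}\exp(R+\log P)$ is concave on positive definite matrices (Lieb [L, Theorem 6]).

The following observation is also used in [GPPR].

**Lemma 6.** If all rows of a finite rectangular symbol $\phi$ have $V_1$ norm at most $1$, then $\|M_\phi\|_p\le Cp^*$.

*Proof.* By summation by parts, each row is an absolutely convex combination of indicators of half-lines. Choosing independently in each row writes $\phi$ as an average of symbols $c_x\mathbf 1_{y\ge a_x}$ with $|c_x|\le1$. After sorting the rows by $a_x$, each is a restriction of triangular truncation followed by a diagonal contraction. ∎

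### Reduction to dyadic martingales

Assume $[m]_1\le1$. We use the one-third trick. For $\sigma=0,1$, consider the nested dyadic partitions whose half-open cells at level $n$ have endpoints in $2^n(\mathbb Z+(-1)^n\sigma/3)$. Let $\Omega_n^\sigma$ be the set of pairs lying in opposite halves of a cell of level $n$.

A pair with $2^{j-1}\le|x-y|<2^j$ is separated at level $j-1$ by both systems. At level $j+2$, at least one system does not separate it, because endpoints of the two systems are at least $2^{j+2}/3$ apart. So the pair lies in $\Omega_{j+i}^\sigma$ for some $(\sigma,i)\in\{0,1\}\times\{0,1,2\}$. Assign it to the first such $(\sigma,i)$.

This splits the off-diagonal part of $m$ into six symbols of the form $\sum_nm_n$. In each, $m_n$ is supported in $\Omega_n=\Omega^\sigma_n$ and in a single band $2^{j-1}\le|x-y|<2^j$. Each row or column of $m_n$ is that of $m$ restricted to boundedly many intervals in this band, so its $V_1$ norm is at most $C$.

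The diagonal part of $m$ acts contractively. Fix one of the six symbols, and write $Y_n=M_{m_n}A$ and $Y=\sum_nY_n$.

### Square functions cost a factor $p$

**Lemma 7.** For $2<p<\infty$,
$$\Big\|\Big(\sum_nY_n^*Y_n\Big)^{1/2}\Big\|_p+\Big\|\Big(\sum_nY_nY_n^*\Big)^{1/2}\Big\|_p\le Cp\|A\|_p.$$

*Proof.* We first show, by the Fefferman-type argument of Pisier and Xu [PX], that matrices $B_n$ supported in $\Omega_n$, $1\le n\le L$, satisfy
$$\Big\|\sum_nB_n\Big\|_{p'}\le\sqrt2\,\Big\|\Big(\sum_nB_n^*B_n\Big)^{1/2}\Big\|_{p'}.\tag{8}$$
Put $s=p'/2\in(1/2,1)$ and $T_n=\delta I+\sum_{j\le n}B_j^*B_j$, where $\delta>0$. Let $W_n=T_n^{1-s}$ for $n\ge1$, and $W_0=0$. The $W_n$ increase, by operator monotonicity. Each row of $B_n$ is supported in one cell of level $n-1$, so $W_n$ is block diagonal at level $n-1$.

Let $X$ be any matrix and $X_n$ its restriction to $\Omega_n$. By Cauchy–Schwarz,
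$$\Big|\operatorname{tr}X^*\sum_nB_n\Big|^2\le\sum_n\operatorname{tr}(W_n^{-1}B_n^*B_n)\cdot\sum_n\operatorname{tr}(W_nX_n^*X_n).$$
The first factor is $\sum_n\operatorname{tr}T_n^{s-1}(T_n-T_{n-1})\le s^{-1}\operatorname{tr}T_L^s$, by concavity of $T\mapsto\operatorname{tr}T^s$.

Let $P$ be the projection onto a cell of level $j-1$. The matrices $X_nP$, $n\ge j$, consist of disjoint sets of rows of $XP$. Hence $\sum_{n\ge j}PX_n^*X_nP\le PX^*XP$. The second factor therefore equals
$$\sum_j\operatorname{tr}\Big((W_j-W_{j-1})\sum_{n\ge j}X_n^*X_n\Big)\le\operatorname{tr}(W_LX^*X)\le(\operatorname{tr}T_L^s)^{1-2/p}\|X\|_p^2.$$
Letting $\delta\to0$ proves (8).

Now let $(R_n)$ satisfy $\|(\sum R_n^*R_n)^{1/2}\|_{p'}\le1$, and put $B_n=M_{\overline{m_n}}R_n$. Apply Lemma 6 to the matrix obtained by stacking the $R_n$ vertically. It gives $\|(\sum B_n^*B_n)^{1/2}\|_{p'}\le Cp$. By (8),
$$\Big|\sum_n\operatorname{tr}Y_n^*R_n\Big|=\Big|\operatorname{tr}A^*\sum_nB_n\Big|\le Cp\|A\|_p.$$
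Duality gives the first estimate. Transposition gives the second. ∎

### Summation costs a factor $\sqrt p$

The next lemma rests on a matrix form of the Chang–Wilson–Wolff inequality [CWW]. Lieb's theorem is used as in Tropp [T]. We write $s_i$ and $\lambda_i$ for singular values and eigenvalues in decreasing order. Put
$$\psi(t)=\sqrt t\quad(0\le t\le1),\qquad\psi(t)=(1+\log t)^{3/2}\quad(t\ge1).$$

**Lemma 8.** If $A$ is a partial isometry of rank $k$, then $\frac1l\sum_{i\le l}s_i(Y)\le C\psi(k/l)$ for all $l\ge1$.

*Proof.* Since $\|Y\|_2^2\le k$, the case $l\ge k$ follows from Cauchy–Schwarz. For $0<t\le1$, put
$$Z_n=\begin{pmatrix}0&Y_n\\Y_n^*&0\end{pmatrix},\qquad H_n=\sum_{j\le n}\Big(tZ_j-\frac{t^2}2Z_j^2\Big).$$
These matrices are indexed by two copies of our list, and $Z_n$ is supported in $\Omega_n$. The matrix $R=H_{n-1}-t^2Z_n^2/2$ is block diagonal at level $n-1$.

Consider the diagonal unitary equal to $1$ on the left halves and $-1$ on the right halves of the cells of level $n$. Conjugation by it fixes $R$ and changes the sign of $Z_n$. Lieb's theorem and $\log\cosh u\le u^2/2$ therefore give
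$$\operatorname{tr}e^{H_n}=\tfrac12\sum_\pm\operatorname{tr}e^{R\pm tZ_n}\le\operatorname{tr}e^{R+\log\cosh tZ_n}\le\operatorname{tr}e^{H_{n-1}}.$$
So the final matrix $H$ satisfies
$$\operatorname{tr}(e^H-I-H)\le-\operatorname{tr}H=t^2\|Y\|_2^2\le k.\tag{9}$$

For $1\le i\le k$, choose $u=3+\log(k/i)$ and $t=u^{-1/2}$. The function $e^v-1-v$ is nonnegative and exceeds $k/i$ for $v\ge u$. Thus (9) gives $\lambda_i(H)\le u$. Lemma 7 at exponent $u$ gives
$$\lambda_i\Big(\sum_nZ_n^2\Big)^{1/2}\le Cu\,(k/i)^{1/u}\le C'u.$$
Since $\sum Z_n=H/t+(t/2)\sum Z_n^2$, Weyl's inequality yields $s_{2i-1}(Y)\le Cu^{3/2}$. Hence $s_i(Y)\le C(1+\log(k/i))^{3/2}$ for $i\le k$. Averaging over $i\le l$ finishes the proof. ∎

### The upper bound

For general $A$, the singular value decomposition gives $A=\sum_k(s_k(A)-s_{k+1}(A))V_k$, where $V_k$ is a partial isometry of rank $k$. The sum of the $l$ largest singular values is a norm. Hence Lemma 8 implies
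$$s_l(Y)\le C\sum_k(s_k(A)-s_{k+1}(A))\,\psi(k/l)=C\int_0^\infty s_{\lceil lt\rceil}(A)\,\psi'(t)\,dt.$$
Moreover $\sum_{l\ge1}s_{\lceil lt\rceil}(A)^p\le t^{-1}\|A\|_p^p$. For $p\ge4$, Minkowski's inequality gives
$$\frac{\|Y\|_p}{\|A\|_p}\le C\int_0^\infty t^{-1/p}\psi'(t)\,dt\le C\Big(2+\frac32\int_0^\infty(1+v)^{1/2}e^{-v/p}dv\Big)\le C'p^{3/2}.$$
Sum the six pieces and the diagonal. Interpolation with $S_2$ and duality give the remaining exponents.

### The lower bound

This is a matrix version of the known scalar lower bound (see [TW]). Let $p\ge2$, $N=\lceil p\rceil$ and $n_j=4^{N+j}$. The function
$$f(\theta)=\Big(\sum_{k=1}^{2^N}\frac{\sin k\theta}k\Big)\prod_{j=1}^N\Big(1+\frac i{\sqrt N}\cos n_j\theta\Big)$$
is bounded by an absolute constant. Its Fourier coefficient at $n_j+k$ is $1/(4k\sqrt N)$, for $1\le j\le N$ and $1\le k\le2^N$.

Let $\phi$ be the indicator of these frequencies, and put $m(x,y)=\phi(y-x)$. Each dyadic block meets the support of $\phi$ in at most one interval, so $[m]_1\le C$.

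Let $A=(\hat f(y-x))_{1\le x,y\le d}$, where $d=4\cdot16^N$. Then $\|A\|_p\le d^{1/p}\|f\|_\infty\le C$. Testing $M_mA$ on the constant unit vector gives
$$\|M_mA\|_p\ge\frac1d\sum_{x,y}(M_mA)_{xy}\ge\frac N2\sum_{k=1}^{2^N}\frac1{4k\sqrt N}\ge cN^{3/2}.$$
Duality covers $p<2$. Theorem B is proved. ∎

## 6. Sufficiency of (a) in Theorem A

We use approximation by step functions, as in [CRS]. Let $\|\phi\|_{V_q(I)}\le1$ on a finite interval, and let $0<\epsilon\le1$. Moving from left to right, hold the current value until $\phi$ differs from it by more than $\epsilon$, and then update it. The resulting step function is within $\epsilon$ of $\phi$. Its jumps exceed $\epsilon$ and their $q$-th powers sum to at most $1$, so its $V_1$ norm is at most $2\epsilon^{1-q}$.

This treats rows alone, which is enough for (d). For (b) we need rows and columns simultaneously, and we get this from the square functions of §5. By duality assume $p>2$; the case $p=2$ is trivial.

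**Rows.** Let $\phi$ be a finite rectangular symbol whose rows have $V_q$ norm at most $1$. Taking differences of the approximations with $\epsilon=2^{-i}$ gives $\phi=\sum_{i\ge0}\phi_i$. Here $\sup|\phi_i|\le C2^{-i}$, and the rows of $\phi_i$ have $V_1$ norm at most $C2^{i(q-1)}$.

By (a), we can choose $p_1\in(p,\infty)$ with
$$\vartheta=\frac{1/2-1/p}{1/2-1/p_1}<\frac1q.$$
Interpolating between $S_2$ and Lemma 6 on $S_{p_1}$ gives $\|M_{\phi_i}\|_p\le C_{p,q}2^{-i(1-q\vartheta)}$. Hence
$$\|M_\phi\|_p=\|M_\phi\|_{p'}\le C_{p,q}.\tag{10}$$
This proves (d).

**Rows and columns.** Suppose $[m]_q\le1$, and decompose $m$ as in §5. The rows and columns of each $m_n$ have $V_q$ norm at most $C$. In the proof of Lemma 7, use (10) in place of Lemma 6. Both square functions of $(Y_n)$ then have $S_p$ norm at most $C_{p,q}\|A\|_p$.

The $Y_n$ are martingale differences for the filtration of block-diagonal algebras. The noncommutative Burkholder–Gundy inequality [PX, Theorem 2.1] states that, for $2\le p<\infty$,
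$$\Big\|\sum_nY_n\Big\|_p\le C_p\max\Big\{\Big\|\Big(\sum_nY_n^*Y_n\Big)^{1/2}\Big\|_p,\ \Big\|\Big(\sum_nY_nY_n^*\Big)^{1/2}\Big\|_p\Big\}.$$
This proves (b).

Finally, (b) implies (c), and §4 shows that each of (c) and (d) implies (a). Theorem A is proved. ∎
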